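# Hierarchical Congestion Approximators of Nearly Optimal Quality in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A hierarchical congestion approximator (HCA) is a laminar family of cuts that determines the congestion needed for any single-commodity demand, up to a factor called its quality. For $n$-vertex graphs, the best known qualities were $O(\log^2 n\log\log n)$ in near-linear time, $O(\log^{1.5}n\log\log n)$ in polynomial time, and $O(\log n\log\log n)$ without a time bound. The known lower bound is $\Omega(\log n)$.

We compute an HCA of quality $O(\log n\log\log n)$ in near-linear time in unweighted multigraphs. We also prove that every capacitated graph has an HCA of quality $O(\log n)$, which is optimal. Both results rest on a new criterion for the quality of a hierarchy, under which cluster boundaries need not be well linked. The algorithm also uses a cut-matching game whose matchings are sampled from a Markov process driven by a vector-valued flow.

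## 1 Introduction

Every vertex set gives a lower bound on the congestion of a demand: its net demand divided by the capacity leaving it. A *congestion approximator* is a small family of sets for which the best of these bounds is always nearly tight. If the family is laminar, it is called *hierarchical*, and it is equivalent to a tree cut sparsifier.

Räcke [Räc02] proved that HCAs of polylogarithmic quality exist, and polynomial-time constructions followed [BKR03, HHR03]. For single-commodity demands, Räcke and Shah [RS14] obtained quality $O(\log n\log\log n)$ existentially and $O(\log^{1.5}n\log\log n)$ in polynomial time. In near-linear time, quality $O(\log^4 n)$ [RST14, Pen16] was improved to $O(\log^2n\log\log n)$ by Henzinger, Münk and Räcke [HMR25] and by Agassy, Dorfman and Kaplan [ADK25]. Vaughn [Vau26] gave a faster construction of the same quality.

We improve the main theorem of [HMR25] by a factor of $\log n$, in the same setting.

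**Theorem 1.** *Let $G$ be a connected unweighted graph with $n$ vertices and $m\le n^{O(1)}$ edges, where parallel edges are allowed. In time $\tilde O(m)$ one can compute an HCA that w.h.p. has quality $O(\log n\log\log n)$.*

This also improves the best polynomial-time guarantee, and it equals the previous existential one. Our second result closes the existential gap, since quality $\Omega(\log n)$ is sometimes necessary [HMR25].

**Theorem 2.** *Every connected $n$-vertex graph with arbitrary positive capacities has an HCA of quality $O(\log n)$.*

Passing to multi-commodity demands loses at most the flow-cut gap, which is $O(\log n)$; see the appendix of [HMR25].

**Corollary 3.** *For multi-commodity demands, the HCAs of Theorems 1 and 2 have quality $O(\log^2n\log\log n)$ and $O(\log^2 n)$, respectively.*

| Quality | Type | Running time | Work |
|---|---|---|---|
| $O(\log^2n\log\log n)$ | multi | polynomial | [HHR03] |
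| $O(\log n\log\log n)$ | single | existence | [RS14] |
| $O(\log^{1.5}n\log\log n)$ | single | polynomial | [RS14] |
| $O(\log^4n)$ | multi | $\tilde O(m)$ | [RST14, Pen16] |
| $O(\log^2n\log\log n)$ | single | $\tilde O(m)$ | [HMR25, ADK25, Vau26] |
| $O(\log n\log\log n)$ | single | $\tilde O(m)$ | **Theorem 1** |
| $O(\log n)$ | single | existence | **Theorem 2** |
| $\Omega(\log n)$ | single | lower bound | see [HMR25] |

**What remains open.** We do not reach quality $O(\log n)$ in near-linear time; Theorem 1 misses it by a factor of $\log\log n$. Also, for integer capacities our running time is near-linear in the total capacity. We therefore do not improve the capacitated near-linear-time bound of [HMR25], or its parallel bound.

### 1.1 Further Related Work

A distribution over trees achieves quality $O(\log n)$ [Räc08]. For single-commodity demands, Theorem 2 achieves this with one tree.

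Earlier fast constructions lose a logarithm per level in the cut-matching game [KRV09]. Spalding-Jamieson [SJ26] improved the spectral guarantee of that game by a factor of $\log\log n$, which is best possible [She09]. Our game gives the matching player a different task.

Charging a cut against the logarithm of the size reduction it achieves goes back to Seymour [Sey95]. Bansal, Jambulapati and Saranurak [BJS26] and Anand [Ana26] used such charging for polynomial-time expander decompositions with nearly optimal overhead. Their rounding starts from linear programs, which we avoid.

## 2 Technical Overview

### 2.1 Basic Notation and Definitions

**Graphs.** The graph $G=(V,E)$ is connected, has capacities $c_e\ge1$, and has total capacity $m$. Running times are claimed only when all $c_e=1$. We write $c(F)$ for the capacity of an edge set $F$, and $\deg_F(v)$ for the capacity of its edges at $v$. The edges between $S$ and $T$ form the set $E(S,T)$, of capacity $c(S,T)$. For $S\subseteq U$ let $\delta_U(S)=c(S,U\setminus S)$, and let $\delta=\delta_V$. For a function $f$ on vertices, $f(S)$ is its sum over $S$, and $f|_S$ is $f$ set to zero outside $S$.

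**Congestion approximators.** A *demand* is a function $b$ with $b(V)=0$. A family $\mathcal C$ has *quality* $q$ if every demand with $|b(C)|\le\delta(C)$ for all $C\in\mathcal C$ can be routed with congestion $q$. By the max-flow min-cut theorem, it suffices to show $|b(S)|\le q\,\delta(S)$ for all $S\subseteq V$.

**Conventions.** The terms $\tilde O$ and "w.h.p." always refer to the original $n$. Real arithmetic, elementary functions, and uniform, exponential and Gaussian samples have unit cost. We fix $\varepsilon=10^{-3}$ and do not optimize constants.

### 2.2 Our Contribution

**Paying only for new edges.** The constructions in [HHR03, RS14, HMR25] require the whole boundary of a cluster to be well linked inside it. Repairing violations costs a factor of $\log\log n$. We instead give each cluster a vertex weight that dominates its boundary. Only *newly added* weight must be connected to the majority of the existing weight. No cluster ever needs repair, and exact cuts then give Theorem 2.

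**Paying for many levels at once.** An approximate cut routine would lose its approximation factor on each level. We allow the routine to return a partition that is $k$ times too expensive, provided its parts are $e^k$ times smaller. These factors $k$ sum to $O(\log n)$ along every root-leaf path.

**Vector flows.** Suppose the cut player supplies vectors with $e^{O(k)}$ distinct values. We try to route these vectors, scaled by $\sqrt k$, by a flow of bounded Euclidean norm on each edge. If this succeeds, a Markov process turns the flow into paths of constant congestion between distant vectors. If it fails, we obtain an embedding of the graph with short edges. Partitioning that embedding costs another factor of $\sqrt k$, giving the permitted factor $k$.

There are $O(\log\log n)$ relevant scales of $k$, and each round makes progress on one of them. This is the only source of the factor $\log\log n$ in Theorem 1.

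## 3 Building Blocks

We use the following known results.

**Fact 4.** *In a graph with polynomially bounded integer capacities, each of the following can be computed w.h.p. in time near-linear in the number of edges.*

1. *An HCA of polylogarithmic quality* [RST14, Pen16].
2. *For a demand and $\zeta\ge1/\operatorname{polylog}n$, a flow routing it and a cut proving that its congestion is within a factor $1+\zeta$ of optimal* [She13, Pen16].
3. *From a feasible $s$–$t$ flow of value $x$, an integral one of value at least $\lfloor x\rfloor$* [KP15].
4. *A $2$-fair $s$–$t$ cut: a cut together with a feasible $s$–$t$ flow that sends at least half the capacity of every cut edge toward the side of $t$* [LNPS23, LL25].

On small graphs we repeat these algorithms $O(\log n)$ times. Outputs 2–4 can be checked, and for output 1 we take the union of the families.

**Building Block** $\mathrm{FairCut}(U,\gamma,s,t)$. Given $\gamma\ge1$ and nonnegative functions $s,t$ on $U$, return $Y\subseteq U$ with

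$$\gamma\,\delta_U(Y)+t(Y)\le2s(Y),\tag{F1}$$

$$s(S)+\gamma\,c(S,Y)\le2t(S)+2\gamma\,\delta_{U\setminus Y}(S)\quad\text{for all }S\subseteq U\setminus Y.\tag{F2}$$

As in [HMR25], this follows from Fact 4(4). Scale $G[U]$ by $\gamma$, and attach a source and a sink with capacities $s$ and $t$. Let $Y$ be the source side of a $2$-fair cut. Flow conservation on $Y$ gives (F1), and conservation on $S$ gives (F2). In our unweighted algorithm, all inputs become polynomially bounded integers after scaling.

The second building block is new. For $R\subseteq U$, a *shattering of $R$ at rate $N$* consists of a number $k\ge\ln2$ and a partition $\mathcal Q$ of $R$. Each part has at most $e^{-k}|U|$ vertices, and the edges between parts have capacity $O(kN)$.

**Building Block** $\mathrm{CertifyOrSplit}(U,\mu,N)$, with integer *loss* $\Gamma\ge1$. Here $G[U]$ is connected, $\mu$ is a probability measure on $U$, and the *rate* $N$ is a positive integer. Return one of the following.

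- A *certificate*: a function $p\ge0$ with $p(U)\le2\varepsilon N$ such that
$$N\mu(S)\le\Gamma\delta_U(S)+p(S)\quad\text{whenever }\mu(S)\le9/10.$$
- A *split*: a set $R\subseteq U$ with $\delta_U(R)\le N$ and $\mu(R)\ge\varepsilon/2$. It is *light* if $\mu(R)\le1/2$. Otherwise it must come with a shattering at rate $N$.

For $N\le\Gamma$, connectivity makes $p=0$ a certificate, and we always return it.

**Theorem 5.** *In unweighted graphs and for $N\le n^{O(1)}$, CertifyOrSplit can be implemented w.h.p. with loss $\Gamma=O(\log\log n)$ in time $\tilde O(|E(G[U])|+N)$.*

We prove this in Section 7.

## 4 Congestion Approximator

A *hierarchy* is a rooted tree of vertex sets, called clusters. The root is $V$, the leaves are singletons, and the children of a cluster partition it. A single child is allowed. Let $F_A$ be the set of edges between different children of $A$.

In a *weighted hierarchy*, each non-leaf cluster $A$ has an *added weight* $\nu_A\ge\deg_{F_A}$ on its vertices. Define weights by

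$$\omega_V\equiv1/n,\qquad\omega_C=(\omega_A+\nu_A)|_C\quad\text{for each child }C\text{ of }A.$$

Every edge leaving $C$ was cut at an ancestor, so $\omega_C(C)\ge\delta(C)$.

Numbers $\kappa_A(e)\ge0$ on the edges of $G[A]$ *pay for* $\nu_A$ if

$$\nu_A(S)\le\sum_{e\in E(S,A\setminus S)}\kappa_A(e)\,c_e\quad\text{for all }S\subseteq A\text{ with }\omega_A(S)\le\tfrac34\omega_A(A).\tag{1}$$

**Theorem 6.** *Suppose $\kappa_A$ pays for $\nu_A$ at every non-leaf cluster, and $\sum_A\kappa_A(e)\le\kappa$ for every edge $e$. Then the clusters form an HCA of quality $1+2\kappa$.*

*Proof.* Fix $\emptyset\ne S\subsetneq V$. We assign labels $z_A\in\{0,1\}$ from the root down. Given $z_A$, let $S_A=\{v\in A:\mathbf 1_S(v)\ne z_A\}$ and $\Psi(A)=\omega_A(S_A)$.

Label the root so that $\Psi(V)\le1/2$. A child $C$ inherits the label of its parent unless more than $3/4$ of its weight disagrees with that label. In that case $C$ *flips* the label. Thus $\Psi(A)\le\frac34\omega_A(A)$ always holds. In particular, every leaf $\{v\}$ has label $\mathbf 1_S(v)$ and $\Psi(\{v\})=0$.

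A flip lowers the disagreeing weight in $C$ by at least $\omega_C(C)/2\ge\delta(C)/2$. Hence

$$\sum_{C\text{ child of }A}\Psi(C)+\frac12\sum_{\substack{C\text{ child of }A\\ C\text{ flips}}}\delta(C)\le\Psi(A)+\nu_A(S_A).$$

The set $S_A$ is $A\cap S$ or $A\setminus S$, and (1) applies to it. Summing over $A$ and using $\delta(S)\ge1$ gives

$$\sum_{C\text{ flips}}\delta(C)\le1+2\kappa\,\delta(S)\le(1+2\kappa)\,\delta(S).$$

Finally, $\mathbf 1_S=z_V\mathbf 1_V+\sum_{C\text{ flips}}\pm\mathbf 1_C$. A demand with $|b(C)|\le\delta(C)$ on all clusters therefore has $|b(S)|\le(1+2\kappa)\delta(S)$. ∎

## 5 Hierarchy Construction Algorithm

We measure the progress of a vertex $v$ in a cluster $A$ by

$$\Phi_A(v)=2\ln\omega_A(v)-\ln\omega_A(A)-\ln|A|.$$

If $C$ is the child containing $v$, the *gain* of $v$ at $A$ is $\Phi_C(v)-\Phi_A(v)$. Section 6 implements the following subroutine from CertifyOrSplit with any loss $\Gamma$.

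**Subroutine** $\mathrm{PartitionCluster}(A,\omega_A)$. Given a connected cluster with $|A|\ge2$, return connected children and an added weight $\nu_A$ with these properties.

- **(P1)** Every vertex has gain $\Omega(1)$, unless its child is a singleton.
- **(P2)** Some $\kappa_A$ pays for $\nu_A$ and satisfies $\kappa_A(e)=O(\Gamma)\cdot\max\{1,\text{gain of }v\}$ for each endpoint $v$ of $e$.
- **(P3)** Either $\nu_A=\deg_{F_A}$, or both $\nu_A\le\omega_A+\deg_{F_A}$ and $\omega_A(A)=O(\Gamma m)$.

With Theorem 5, the subroutine takes time $\tilde O(|E(G[A])|)$.

**Algorithm** ConstructHierarchy. Start with $V$ and $\omega_V\equiv1/n$. Apply PartitionCluster recursively until all clusters are singletons.

**Lemma 7.** *The resulting hierarchy has height $O(\log(\Gamma m))$ and quality $O(\Gamma\log(\Gamma m))$.*

*Proof.* Fix $v$. The terms $\deg_{F_A}(v)$ sum to at most $m$ along its root-leaf path. By (P3), $\omega_A(v)=O(\Gamma m)$ throughout. Hence $\Phi_A(v)\le\ln\omega_A(v)=O(\log(\Gamma m))$, while $\Phi_V(v)=-3\ln n$.

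All gains on the path except possibly the last are $\Omega(1)$. Both the length of the path and the sum of $\max\{1,\text{gain}\}$ along it are therefore $O(\log(\Gamma m))$. Now apply (P2) and Theorem 6. ∎

*Proof of Theorem 1.* Use $\Gamma=O(\log\log n)$ from Theorem 5. Lemma 7 gives quality $O(\log n\log\log n)$ and height $O(\log n)$. Clusters at the same depth are disjoint, so each depth takes time $\tilde O(m)$. ∎

## 6 Partitioning a Cluster

We first turn a certificate into an expanding induced subgraph. This is a form of expander trimming [SW19].

**Lemma 8 (Trimming).** *Suppose we have a certificate for $(U,\mu,N)$, an integer $\Lambda\ge1$, and a function $s\ge0$ with $s(U)\le\Lambda N$. One call to FairCut gives $W\subseteq U$ with $\mu(U\setminus W)\le24\varepsilon$ and $\delta_U(W)<N$, such that*

$$N\mu(S)+c(S,U\setminus W)+s(S)/\Lambda=O(\Gamma)\,\delta_W(S)\tag{2}$$

*for all $S\subseteq W$ with $\mu(S)\le9/10$.*

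*Proof.* Let $Y=\mathrm{FairCut}(U,\Gamma,p+\varepsilon s/\Lambda,N\mu/4)$ and $W=U\setminus Y$. By (F1), $\Gamma\delta_U(Y)+N\mu(Y)/4\le6\varepsilon N$, which gives the first two bounds. By (F2),

$$p(S)+\varepsilon s(S)/\Lambda+\Gamma c(S,Y)\le N\mu(S)/2+2\Gamma\delta_W(S).$$

The certificate says $N\mu(S)\le\Gamma\delta_W(S)+\Gamma c(S,Y)+p(S)$. Together these give $N\mu(S)\le6\Gamma\delta_W(S)$. Substituting this into the display proves (2). ∎

### 6.1 The Algorithm

Write $\omega=\omega_A$, $F=F_A$, $M=\omega(A)$, $\mu=\omega/M$, and $\mu_U=\mu|_U/\mu(U)$. Let $m_A$ be the total capacity of $G[A]$. Let $\alpha>0$ be a sufficiently small constant, and let $N^*$ be the largest power of two not exceeding $\max\{1,\alpha M\}$.

To *cut along* $(W,\mathcal X)$ means to take as children the connected components of $A\setminus W$ and of the sets $X\cap W$, for $X\in\mathcal X$. The added weight is $\nu=\deg_F$, except in Step 3.

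**Algorithm** $\mathrm{PartitionCluster}(A,\omega)$.

1. *(Heavy vertex.)* If $N^*>5\Gamma m_A$ and some vertex $z$ has $\mu(z)>3/4$, return $\{z\}$ and the components of $A\setminus\{z\}$.
2. Call $\mathrm{CertifyOrSplit}(A,\mu,N)$ for $N=1,2,4,\dots,N^*$, stopping at the first split.
3. *(Doubling.)* If there was no split, trim the certificate at rate $N^*$ with $s=0$ to get $W$. Cut along $(W,\{A\})$, set $\nu=\omega|_W+\deg_F$, and return.
4. Otherwise we have a certificate at some rate $N_0$ and a split $R_0$ at rate $2N_0\le\alpha M$. Trim that certificate with $s=0$ to get $U_0$. For $i=0,1,\dots$ do the following.
   - (a) If $R_i$ is light, set $\mathcal X=\{R_i,A\setminus R_i\}$ and go to Step 5.
   - (b) Let $U'=U_i\cap R_i$ and $s(v)=c(v,A\setminus U')$. Compute $Y=\mathrm{FairCut}(U',2,s,100N_0\mu)$ and set $U''=U'\setminus Y$.
   - (c) If every component of $G[U'']$ has measure at most $9/10$, let $\mathcal X$ consist of these components and $A\setminus U''$, and go to Step 5. Otherwise let $U_{i+1}$ be the component of measure above $9/10$.
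   - (d) Call $\mathrm{CertifyOrSplit}(U_{i+1},\mu_{U_{i+1}},N_0/2^i)$. If it returns a certificate, go to Step 6. Otherwise call the split $R_{i+1}$.
5. *(Balanced.)* Trim the certificate for $(A,\mu,N_0)$, where $s$ is the degree in the edges between parts of $\mathcal X$. Call the result $W$, cut along $(W,\mathcal X)$, and return.
6. *(Shattering.)* Let $U=U_{i+1}$, and let $(k,\mathcal Q)$ be the shattering of $R_i\supseteq U$. Trim the certificate for $U$, where $s$ is the degree in the edges of $G[U]$ between parts of $\mathcal Q$. Call the result $W$, cut along $(W,\mathcal Q)$, and return.

The loop finds a certificate *inside* the set that will be shattered. As a result, only edges whose endpoints gain $\Omega(k)$ are charged the factor $k$.

### 6.2 Analysis

**Lemma 9.** *Throughout Step 4, the sets $R_i,U_i,U',U''$ have $\delta_A(\cdot)\le5N_0$, and $\mu(U'')\ge1/3$. Moreover, for all $S\subseteq U_{i+1}$,*

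$$c(S,A\setminus U_{i+1})\le200N_0\mu(S)+4\delta_{U_{i+1}}(S).\tag{3}$$

*Proof.* Initially $\delta_A(U_0)<N_0$. Intersecting with $R_i$ adds at most $2N_0/2^i$ to the boundary. By (F1), $\delta_{U'}(Y)\le s(Y)$, so

$$\delta_A(U'')=\delta_A(U')-s(Y)+\delta_{U'}(Y)\le\delta_A(U').$$

Passing to a component adds no boundary. Summing over $i$ gives the bound $5N_0$. It also covers $R_i$, because $\delta_A(R_0)\le2N_0$ and $R_i\subseteq U_i$ for $i\ge1$.

In (b) the split is not light, so $\mu(U')\ge0.45$. By (F1), $100N_0\mu(Y)\le10N_0$, and hence $\mu(U'')\ge0.35$. Inequality (3) follows from (F2). ∎

**Lemma 10.** *The algorithm satisfies (P1)–(P3) and the stated running time.*

*Proof.* **Rates and running time.** If no vertex has measure above $3/4$, some set has measure in $[1/4,3/4]$. A certificate for $A$ then implies $N/4\le\Gamma m_A+2\varepsilon N$, so $N\le5\Gamma m_A$. Together with Step 1, this shows that all rates are at most $10\Gamma m_A$. It also shows that Step 3 is executed only if $M\le2N^*/\alpha=O(\Gamma m)$, which proves (P3).

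The loop ends at the latest when the rate reaches $1$. There are thus $O(\log(\Gamma m_A))$ calls to the building blocks, which gives the running time.

**Gains.** The weight of a vertex never decreases, and clusters never grow.

- In Step 1, every child other than $\{z\}$ has weight at most $M/4+m_A\le M/2$.
- In Step 3, $c(F)<N^*$. If $N^*=1$ this forces $F=\emptyset$, so $c(F)\le\alpha M$ in all cases. A vertex of $W$ doubles its weight and its child weighs at most $3M$, so it gains at least $\ln(4/3)$. Children outside $W$ weigh at most $(24\varepsilon+\alpha)M$.
- In Step 5, all parts of $\mathcal X$ have measure at most $1-\varepsilon/3$, and $c(F)=O(N_0)=O(\alpha M)$. For small $\alpha$, every child weighs at most $(1-\varepsilon/6)M$.
- In Step 6, $c(F)=O(kN_0)\le kM/2$ for small $\alpha$. A child inside $W$ has weight at most $e^{k/2}M$ and size at most $e^{-k}|A|$, so its vertices gain at least $k/2$. Children outside $W$ weigh at most $(0.1+24\varepsilon)M+6N_0\le M/2$.

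This proves (P1).

**Payment.** Fix $S\subseteq A$ with $\mu(S)\le3/4$. In Step 1 we have $z\notin S$, so $\nu(S)=c(S,z)\le\delta_A(S)$.

In the other steps, every edge of $F$ has an endpoint in $W$. Therefore

$$\deg_F(S)\le2\deg_F(S\cap W)+c\big(F\cap E(S,A\setminus S)\big).\tag{4}$$

In Steps 3 and 5 we can take $\Lambda=O(1)$. Then (2) bounds $\deg_F(S\cap W)$ by $O(\Gamma)\delta_W(S\cap W)$. In Step 3 it gives the same bound for $\omega(S\cap W)\le(2/\alpha)N^*\mu(S\cap W)$. So $\kappa_A=O(\Gamma)$ pays in both steps.

In Step 6 we take $\Lambda=O(k)$ and use

$$\deg_F(S\cap W)\le s(S\cap W)+c(S\cap W,U\setminus W)+c(S\cap U,A\setminus U).$$

Since $\mu_U(S\cap W)\le5/6$, inequality (2) bounds the first two terms by $O(\Gamma k)\delta_W(S\cap W)$. By (3) and $U\subseteq U_0$, the third term is at most $200N_0\mu(S\cap U_0)+4\delta_A(S)$. This is $O(\Gamma)\delta_A(S)$, by (2) for $U_0$.

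We may thus take $\kappa_A=O(\Gamma k)$ inside $W$ and $\kappa_A=O(\Gamma)$ elsewhere. This proves (P2). ∎

### 6.3 Proof of Theorem 2

Merge parallel edges and scale the smallest capacity to $1$. Implement FairCut by an exact minimum cut.

Implement CertifyOrSplit with $\Gamma=1$ as follows. Start with $X=\emptyset$. While $\mu(X)<\varepsilon$ and some $S$ satisfies $\mu(S)\le9/10$ and $\delta_U(S)<N\mu(S\setminus X)$, add $S$ to $X$. This maintains $\delta_U(X)\le N\mu(X)$. If the process ends with $\mu(X)<\varepsilon$, then $p=N\mu|_X$ is a certificate. Otherwise $\varepsilon\le\mu(X)\le9/10+\varepsilon$, and the lighter of $X$ and $U\setminus X$ is a light split.

Step 6 never occurs, so $\kappa_A=O(1)$ everywhere. Lemma 7 gives a finite hierarchy of quality $O(\log m)$. It remains to replace $m$ by $n$.

Consider the *share* $\omega_A(v)/\omega_A(A)$ of a vertex $v$. In a doubling step, (F1) gives $c(F)\le2p(A\setminus W)\le2\omega(A\setminus W)$. A child inside $W$ therefore weighs at most $2M$, and the share of $v\in W$ does not decrease. In every other step, except possibly the last one for $v$, its child weighs at most $(1-\varepsilon/6)M$. So the share is always at least $1/n$, and there are only $O(\log n)$ such other steps.

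We now refine the payment in a doubling step. By (2) and (4), it suffices to charge $O(1)$ on edges inside $W$ and $1$ on edges of $F$. Each edge lies in $F$ only once. We make two changes inside $W$.

- If $S\cap W\ne\emptyset$ in (1), then (2) gives $\delta_W(S\cap W)=\Omega(M/n)$. For a large constant $C$, edges with $c_e\le M/(Cn^3)$ supply at most half of this capacity. Set their charges to zero and double the others.
- Since $\nu(A)\le2M$, we may cap each charge at $2M/c_e$.

Both changes preserve (1). Fix an edge $e$ with endpoint $v$, and consider the doubling steps in which $e$ lies inside $W$. In each of them $\omega(v)\le M\le n\,\omega(v)$, and $\omega(v)$ at least doubles. Steps with $\omega(v)<c_e/n$ contribute a geometric sum of size $O(1)$. Steps with $\omega(v)\ge Cn^3c_e$ contribute nothing. Only $O(\log n)$ steps lie in between.

Thus $\sum_A\kappa_A(e)=O(\log n)$, and Theorem 6 applies. ∎

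## 7 A Cut-Matching Game with Vector Flows

This section proves Theorem 5. Let $H=G[U]$ be connected and unweighted. The game is played on $N$ *tokens*. Token $i$ has a home $a_i\in U$, and $\tau(S)$ counts the tokens with homes in $S$. A procedure is *fast* if it takes time $\tilde O(|E(H)|+N)$ and succeeds w.h.p.

Let $\lambda=\log_2\log_2n+O(1)$ be an integer with $2^{2^\lambda}\ge N$. Section 7.3 fixes a parameter $\beta=\Theta(1/\lambda)$, and we assume $N\ge4/\beta$. All vectors have dimension $d=O(\log n)$. For $\mathbf v:[N]\to\mathbb R^d$ write $\|\mathbf v\|_N^2=\frac1N\sum_i\|\mathbf v_i\|^2$.

A *coupling* is a symmetric nonnegative $N\times N$ matrix $D$ with row sums $1$ and $\tilde O(N)$ nonzero entries. It has *congestion* $c$ if $\sum_{a_i\in S,\,a_j\notin S}D_{ij}\le c\,\delta_U(S)$ for all $S\subseteq U$. Define

$$\mathcal E_D(\mathbf v)=\frac1N\sum_{i,j}D_{ij}\|\mathbf v_i-\mathbf v_j\|^2.$$

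A *bottleneck* is a set $R$ with $\tau(R)\ge2\delta_U(R)+\beta N/2$, together with a shattering of $R$ at rate $N$. Put $\eta=\varepsilon/400$ and $\sigma=\eta/10$.

**Lemma 11 (Matching Player).** *Suppose $\|\mathbf v_i\|\le1$ for all $i$, $\sum_i\mathbf v_i=0$, and $\|\mathbf v\|_N^2\ge\sigma$. A fast procedure returns either a bottleneck or a coupling $D$ of congestion $O(1)$ with $\mathcal E_D(\mathbf v)=\Omega(1/\lambda)$.*

**Lemma 12 (Cut Player).** *A fast procedure returns either a bottleneck or a function $q\ge0$ with $q(U)\le\varepsilon N$ such that $\tau(S)\le O(\lambda)\delta_U(S)+q(S)$ whenever $\tau(S)\le0.96N$.*

### 7.1 Algorithm CertifyOrSplit

*Proof of Theorem 5.* Choose $\Gamma=\Theta(\lambda)$ large enough, and at least $8/\beta$. We may assume $N>\Gamma$.

Root a spanning tree of $H$. Place tokens so that the subtree $X$ below each vertex holds $\lfloor N\mu(X)\rfloor$ of them. The demand $N\mu-\tau$ is routed on this tree with congestion below $1$. Hence

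$$|N\mu(S)-\tau(S)|\le\delta_U(S)\quad\text{for all }S.\tag{5}$$

Initially all tokens are active. Run Lemma 12 on the active tokens. If it returns a bottleneck $R$ containing at least $\varepsilon N$ active tokens, then $R$ is a split by (5), and we return it. If the bottleneck contains fewer, deactivate its tokens and start again. There are $O(1/\beta)$ restarts.

If the number of inactive tokens reaches $\varepsilon N$, return the union $R$ of the bottlenecks found. It satisfies $\varepsilon N\le\tau(R)\le2\varepsilon N$ and $\delta_U(R)\le\tau(R)/2$. By (5), it is a light split.

Otherwise some run returns $q$. Let $p(v)$ be $q(v)$ plus the number of inactive tokens at $v$, so $p(U)\le2\varepsilon N$. Consider $S$ with $\mu(S)\le9/10$. If $\delta_U(S)\ge N/20$, the certificate inequality is immediate. Otherwise (5) gives $\tau(S)\le0.95N$, so $S$ holds at most a $0.96$ fraction of the active tokens. Lemma 12 and (5) then give $N\mu(S)\le O(\lambda)\delta_U(S)+p(S)$. ∎

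### 7.2 The Cut Player

We use matrix multiplicative weights [AK16], with diagonal penalties for outliers as in [OV11]. Let $0\preceq M_t\preceq\rho I$. View these matrices as quadratic forms on $\mathbf 1^\perp$, and let $X_t$ be $\exp(-\sum_{s<t}M_s/\rho)$ on that space, normalized to trace $1$. The regret bound is

$$\lambda_{\min}\Big(\sum_tM_t\big|_{\mathbf 1^\perp}\Big)\ge(1-1/e)\sum_t\operatorname{Tr}(X_tM_t)-\rho\ln N.\tag{6}$$

Suppose there are polylogarithmically many rounds and each $M_t$ has $\tilde O(N)$ nonzero entries. Taylor expansion and random projection [AK16] then give a fast procedure for computing vectors $\hat{\mathbf v}_i\in\mathbb R^d$ with sum zero. Their squared norms and distances match those of the rows of $\sqrt N X_t^{1/2}$ within a factor $1\pm0.1$. The additional additive error $n^{-\Omega(1)}$ is absorbed by the slack below.

*Proof of Lemma 12.* In each round we find $M_t$ with $\operatorname{Tr}(X_tM_t)\ge1$. Let $I_t=\{i:\|\hat{\mathbf v}_i\|^2>1/\eta\}$, so $|I_t|\le1.1\eta N$. If $\sum_{i\in I_t}\|\hat{\mathbf v}_i\|^2\ge0.4N$, take $M_t=3\operatorname{diag}(\mathbf 1_{I_t})$.

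Otherwise project each vector onto the ball of radius $\eta^{-1/2}$. The resulting $\mathbf v'$ has $\|\mathbf v'\|_N^2\ge0.49$. Its mean $\bar{\mathbf v}$ has norm at most $\frac1N\sum_{i\in I_t}\|\hat{\mathbf v}_i\|\le\sqrt\eta$. Thus $\mathbf v_i=\frac{\sqrt\eta}2(\mathbf v'_i-\bar{\mathbf v})$ satisfies the hypotheses of Lemma 11, and no distance has increased.

If Lemma 11 returns a bottleneck, we return it. Otherwise its coupling satisfies $\operatorname{Tr}(X_t(I-D))=\Omega(1/\lambda)$. Take $M_t=C\lambda(I-D)$ for a large constant $C$.

We have $\rho=O(\lambda)$. After $\lceil10\rho\ln N\rceil$ rounds, (6) shows that the average $\bar M$ satisfies $\bar M\succeq I/2$ on $\mathbf 1^\perp$. Let $\bar q$ be the contribution of the diagonal rounds to $\bar M$, summed at the homes of the tokens. Then $\bar q(U)\le3.3\eta N$.

For $S$ with $s=\tau(S)/N\le0.96$, put $f_i=\mathbf 1_S(a_i)-s$. Then

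$$\frac{\tau(S)}{50}\le\frac{\|f\|^2}2\le f^\top\bar Mf\le O(\lambda)\delta_U(S)+\bar q(S)+3.3\eta Ns^2.$$

The last term is at most $\tau(S)/100$. So $q=100\bar q$ has the required properties. ∎

### 7.3 The Matching Player

For a partition $\mathcal T$ of the tokens into *cells*, let $\mathbf v^{\mathcal T}$ replace each vector by the mean of its cell. This is an orthogonal projection. Fix the constants $h=6000$ and $B=2^{h+1}$, and set

$$\Delta_0=\frac{h\sigma}{2(\lambda+h)},\qquad L=\frac4{\Delta_0},\qquad\beta=\frac{10^{-4}}L.$$

Section 7.4 proves the following statement for vectors at a single scale.

**Lemma 13.** *Let $1\le K\le n^{O(1)}$ be an integer. Suppose $\mathbf u$ takes at most $(K+1)^B$ values, $\|\mathbf u\|_N=1$, and $\|\mathbf u_i\|^2\le L$ for all $i$. A fast procedure returns one of the following:*

- *(a) a bottleneck;*
- *(b) a partition $\mathcal T$ with at most $K$ cells and $\|\mathbf u^{\mathcal T}\|_N^2\ge1/120$;*
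- *(c) a coupling $D$ of congestion $O(1)$ with $\mathcal E_D(\mathbf u)\ge1/2$.*

We reduce to this case by an energy-increment argument, as in proofs of the regularity lemma. Define the *energy* $\operatorname{en}(\mathcal T)=\|\mathbf v^{\mathcal T}\|_N^2$.

**Lemma 14.** *Given a partition $\mathcal T$ and a coupling $D$, one can compute in time $\tilde O(N)$ a partition with at most $|\mathcal T|^2$ cells and energy at least*

$$\operatorname{en}(\mathcal T)+\tfrac18\mathcal E_D(\mathbf v^{\mathcal T})-\tfrac12\mathcal E_D(\mathbf v).$$

*Proof.* Let $\mathbf y=\mathbf v^{\mathcal T}$. Draw $(i,j)$ with probability $D_{ij}/N$. Expanding the square and using symmetry gives

$$\begin{aligned}\mathbb E\Big\|\mathbf v_i-\frac{\mathbf y_i+\mathbf y_j}2\Big\|^2&=\|\mathbf v-\mathbf y\|_N^2+\tfrac12\mathbb E\langle\mathbf v_i-\mathbf v_j,\mathbf y_i-\mathbf y_j\rangle-\tfrac14\mathcal E_D(\mathbf y)\\&\le\|\mathbf v-\mathbf y\|_N^2+\tfrac12\mathcal E_D(\mathbf v)-\tfrac18\mathcal E_D(\mathbf y).\end{aligned}$$

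For each $i$, choose $j(i)$ with $D_{i,j(i)}>0$ to minimize the norm on the left. Group the tokens by the pair of cells containing $i$ and $j(i)$. The means of these groups approximate $\mathbf v$ at least as well as the chosen midpoints. Pythagoras' theorem gives the claim. ∎

*Proof of Lemma 11.* Let $K_s=1$ for $s<0$ and $K_s=2^{2^s}$ for $s\ge0$. Then $K_s^2\le K_{s+1}$. We maintain partitions $\mathcal T_s$ with at most $K_s$ cells and with energies $e_s$ that are nondecreasing in $s$. Initially $\mathcal T_s$ has one cell for $s<\lambda$ and consists of singletons for $s\ge\lambda$. At all times $e_s=0$ for $s<0$, and $e_s=\|\mathbf v\|_N^2$ for $s\ge\lambda$.

**Choosing a scale.** Put

$$g_s=e_{s+h}-e_s,\qquad r_s=(e_{s+1}-e_s)+(e_{s+h+2}-e_{s+h}).$$

Summing over all integers gives $\sum_s(g_s-hr_s/6)=\frac h2\|\mathbf v\|_N^2$. Only terms with $-h\le s<\lambda$ can be positive. Hence some such $s$ has $g_s\ge\Delta_0$ and $r_s\le g_s/1000$.

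Let $\mathcal A=\mathcal T_s$, and let $\mathcal B$ be the common refinement of $\mathcal T_s$ and $\mathcal T_{s+h}$. Set

$$\Delta=\operatorname{en}(\mathcal B)-\operatorname{en}(\mathcal A)\ge g_s,\qquad\mathbf u=(\mathbf v^{\mathcal B}-\mathbf v^{\mathcal A})/\sqrt\Delta.$$

Then $\|\mathbf u\|_N=1$ and $\|\mathbf u_i\|^2\le L$. Moreover, $\mathbf u$ takes at most $K_{s+h+1}\le(K_s+1)^B$ values. Apply Lemma 13 with $K=K_s$. We are done in case (a), and in case (c) if $\mathcal E_D(\mathbf v)\ge\Delta/64$.

**Improving a partition.** In case (b), use the identity

$$\sqrt\Delta\,\mathbf u^{\mathcal T}=(\mathbf v-\mathbf v^{\mathcal A})^{\mathcal T}-(\mathbf v-\mathbf v^{\mathcal B})^{\mathcal T}.$$

One term on the right has squared norm at least $\Delta/480$. Refining the corresponding partition by $\mathcal T$ raises its energy by at least that much.

In the remaining part of case (c), we have $\Delta/2\le2\mathcal E_D(\mathbf v^{\mathcal A})+2\mathcal E_D(\mathbf v^{\mathcal B})$. So one of these two values of $\mathcal E_D$ is at least $\Delta/8$. Lemma 14 raises the energy of the corresponding partition by at least $\Delta/128$.

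We thus obtain either at most $K_{s+1}$ cells with energy at least $e_s+\Delta/500$, or at most $K_{s+h+2}$ cells with energy at least $e_{s+h}+\Delta/500$. Since $r_s\le\Delta/1000$, this improves $\mathcal T_{s+1}$ or $\mathcal T_{s+h+2}$ by at least $\Delta_0/1000$. Replace that partition, and every later one of smaller energy, and choose a scale again.

The sum $\sum_{0\le s<\lambda}e_s$ is at most $\lambda$, so there are $O(\lambda^2)$ repetitions. ∎

### 7.4 Routing at a Single Scale

A *vector flow* assigns a vector $F_e\in\mathbb R^d$ to each oriented edge, and the opposite vector to its reverse. Its net outflow at $v$ is $\operatorname{div}F(v)$. For $x:U\to\mathbb R^d$ let

$$\operatorname{len}(x)=\sum_{uv\in E(H)}\|x(u)-x(v)\|.$$

We need two tools. The first is proved in Section 7.5.

**Lemma 15.** *Given $x:U\to\mathbb R^d$, $r>0$, and $\ln2\le k=O(\log n)$, a fast procedure computes a partition of $U$ that cuts $O(\sqrt k\operatorname{len}(x)/r)$ edges. Every part with more than $e^{-k}|U|$ vertices is mapped by $x$ into a ball of radius $2r$.*

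The second is a Markov process of the same kind as the Zig-Zag sampler [BFR19]. Consider a finite graph whose nodes $j$ have masses $m_j>0$ and *drifts* $y_j\in\mathbb R^d$. Suppose $F$ is a vector flow with $\operatorname{div}F(j)=m_jy_j$.

A *particle* has a state $(j,g)$ with $g\in\mathbb R^d$. While it is at node $j$, the vector $g$ moves with velocity $y_j$. The particle jumps along an edge $e$ leaving $j$ at rate $\langle F_e,g\rangle_+/m_j$, where $a_+=\max\{a,0\}$. Jumps do not change $g$.

**Lemma 16.** *Choose $j(0)$ proportionally to mass, and let $g(0)$ be an independent standard Gaussian. Then $(j(t),g(t))$ has this same distribution for every $t\ge0$.*

*Proof.* The vector $g$ has bounded speed, so there are almost surely finitely many jumps in finite time. Let $\mathrm{out}_j(g)$ and $\mathrm{in}_j(g)$ be the sums of $\langle F_e,g\rangle_+/m_j$ and $\langle-F_e,g\rangle_+/m_j$ over the edges leaving $j$. Their difference is $\langle y_j,g\rangle$. For the Gaussian density $\varphi$, every trajectory therefore satisfies $\frac{d}{dt}\ln\varphi(g(t))=\mathrm{in}-\mathrm{out}$.

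Consider a trajectory through $j_0,\dots,j_l$ that uses edge $e_i$ at time $t_i$. Up to division by the total mass, its density is

$$m_{j_0}\varphi(g(0))\,e^{-\int_0^t\mathrm{out}}\prod_{i=1}^l\frac{\langle F_{e_i},g(t_i)\rangle_+}{m_{j_{i-1}}}=m_{j_l}\varphi(g(t))\,e^{-\int_0^t\mathrm{in}}\prod_{i=1}^l\frac{\langle F_{e_i},g(t_i)\rangle_+}{m_{j_i}}.$$

The right side is the density of the reversed trajectory in the process for $(-F,-y)$, started from the same distribution. For fixed edges and jump times, $g(0)\mapsto g(t)$ is a translation, so reversal has unit Jacobian. The final state of our process is thus distributed as the initial state of the reversed one. ∎

In particular, the expected number of crossings of $e$ during time $T$ is at most $T\|F_e\|/\sum_jm_j$.

*Proof of Lemma 13.* Put $k=\ln(K+1)$, $\theta=\sqrt k$, and $T=25\sqrt B=O(1)$.

**Step 1: Responding to an embedding.** Given $x:U\to\mathbb R^d$, we either reach outcome (a) or (b), or find locations $z_i\in U$ and vectors $\mathbf w_i$ with the following properties.

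- (i) There are paths from $a_i$ to $z_i$ that together use each edge at most twice.
- (ii) $\sum_i\mathbf w_i=0$, $\|\mathbf w_i\|\le2\sqrt L$, and $\|\mathbf u-\mathbf w\|_N\le0.1$.
- (iii) $\theta\sum_i\langle x(z_i),\mathbf w_i\rangle\le\operatorname{len}(x)$.

Apply Lemma 15 with $r=\operatorname{len}(x)/(2\theta N)$. If $\operatorname{len}(x)=0$, use the partition $\{U\}$ instead. The partition cuts $O(kN)$ edges. Call a part *large* if it has more than $e^{-k}|U|$ vertices. There are at most $K$ large parts; let $Z$ be their union.

Consider the flow problem from the tokens to $Z$, with capacity $2$ on each edge. By Fact 4(2) and (3), we find an integral flow and a cut whose values differ by at most $\beta N/4+1\le\beta N/2$.

Suppose fewer than $(1-\beta)N$ tokens are routed. Then the source side $R\subseteq U\setminus Z$ satisfies $\tau(U\setminus R)+2\delta_U(R)\le(1-\beta/2)N$. Our partition restricts to a shattering of $R$, so we have outcome (a).

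Otherwise, let $z_i$ be the destination of each routed token, and group these tokens by the large part they reach. Let $\mathbf w_i$ be $\mathbf u_i$ minus the mean of its group. For unrouted tokens set $z_i=a_i$ and $\mathbf w_i=0$. Then (i) holds, and $\mathbf w$ is an orthogonal projection of $\mathbf u$.

If $\|\mathbf w\|_N^2<0.99$, add the unrouted tokens to one of the groups. The resulting partition $\mathcal T$ satisfies $\|\mathbf u-\mathbf u^{\mathcal T}\|_N^2\le0.99+4L\beta$, which gives outcome (b). Otherwise (ii) holds. Within each group, the $\mathbf w_i$ sum to zero and the points $x(z_i)$ lie in a ball of radius $2r$. Hence

$$\sum_i\langle x(z_i),\mathbf w_i\rangle\le2r\sum_i\|\mathbf w_i\|\le2rN,$$

which is (iii).

**Step 2: Computing a vector flow.** Following [She13], we use a congestion approximator to measure unrouted demand. Form $H^+$ by adding a vertex $o$ and one edge $oa_i$ for each token. By Fact 4(1), compute an HCA of $H^+$ of quality $q_0=\operatorname{polylog}n$. Replace sets containing $o$ by their complements. A nonempty set $C$ in the family then has boundary capacity $c_C=\delta_U(C)+\tau(C)$.

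Run multiplicative weights with one expert for each set $C$, coordinate, and sign. In each iteration, let $\xi_C\in\mathbb R^d$ hold the probabilities of the positive experts for $C$ minus those of the negative experts. Define $x(v)=\sum_{C\ni v}\xi_C/c_C$ and apply Step 1. Unless it ends the procedure, set

$$b(v)=\theta\sum_{i:z_i=v}\mathbf w_i.$$

On each edge $uv$ of $H$, let $F_{uv}$ be the unit vector in direction $x(u)-x(v)$, or zero if these points coincide. The payoff of an expert is its signed coordinate of $(b-\operatorname{div}F)(C)/c_C$.

By (i), at most $\tau(C)+2\delta_U(C)$ tokens end in $C$. So payoffs have absolute value at most $\rho=O(\theta\sqrt L)$. By (iii), their weighted average is

$$\sum_v\langle x(v),b(v)\rangle-\operatorname{len}(x)\le0.$$

After $J=O(\rho^2\zeta^{-2}\log n)$ iterations, every expert has average payoff at most $\zeta$ [AHK12]. Choose $\zeta=\beta/(2q_0T\sqrt d)$. Then $J$ is polylogarithmic, and each iteration is fast by laminarity.

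Let $\bar b$ and $\bar F$ be the averages over the iterations. Each coordinate of $\bar b-\operatorname{div}\bar F$ is a demand routable in $H^+$ with congestion $q_0\zeta$. Route it with congestion $2q_0\zeta$ using Fact 4(2), and add the result to $\bar F$. We obtain a vector flow $F$ with $\operatorname{div}F=\bar b$. Its norm is at most $2$ on edges of $H$ and at most $\beta/T$ on edges at $o$.

**Step 3: Running a particle.** For each token $i$ and each of the $J$ iterations, create a *copy* node. Using that iteration's data, give it mass $1/J$ and drift $\theta\mathbf w_i$. Attach it to $z_i$ by an edge carrying $\theta\mathbf w_i/J$ toward $z_i$. Give the vertices of $H^+$ zero drift and equal masses that sum to $\beta N$. Lemma 16 applies to this graph.

Regard $\mathbf u$ and $\mathbf w$ as functions on the copies, extended by zero to the other nodes. Start a particle as in Lemma 16, and choose $t$ uniformly in $[0,T]$. We have $g(T)-g(0)=\theta\int_0^T\mathbf w_{j(s)}\,ds$, and $g(0)$ is independent of $j(0)$. Hence

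$$\theta T\,\mathbb E\langle\mathbf w_{j(t)},\mathbf u_{j(0)}\rangle=\mathbb E\langle g(T),\mathbf u_{j(0)}\rangle.\tag{7}$$

The vector $g(T)$ is a standard Gaussian, and $\mathbf u$ has at most $e^{Bk}$ directions. Every unit vector $y$ satisfies $\mathbb E\exp(\langle g(T),y\rangle^2/4)=\sqrt2$. By Jensen's inequality, the largest squared projection onto these directions has expectation at most $4\ln(\sqrt2e^{Bk})\le6Bk$.

By Cauchy–Schwarz, the right side of (7) is at most $\sqrt{6Bk}$. Thus $\mathbb E\langle\mathbf w_{j(t)},\mathbf u_{j(0)}\rangle\le0.1$. Stationarity and (ii) give $\mathbb E\langle\mathbf u_{j(t)},\mathbf u_{j(0)}\rangle\le0.2$, and therefore

$$\mathbb E\|\mathbf u_{j(t)}-\mathbf u_{j(0)}\|^2\ge\frac2{1+\beta}-0.4\ge1.5.\tag{8}$$

**Step 4: Sampling the coupling.** Discard the particle if $j(0)$ or $j(t)$ is not a copy, if it crosses an edge at $o$, or if $\|g(0)\|^2>d/\beta$. These events have total probability at most $4\beta$.

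If $\|g(0)\|^2\le d/\beta$, then $\|g\|\le\Lambda:=\sqrt{d/\beta}+2T\theta\sqrt L$ throughout. We can therefore simulate the particle exactly by rejection. At node $j$, propose each incident edge $e$ at rate $\Lambda\|F_e\|/m_j$, and accept with probability $\langle F_e,g\rangle_+/(\Lambda\|F_e\|)$.

After preprocessing, a proposal takes polylogarithmic time. By stationarity, the expected number of proposals is at most

$$2T\Lambda\sum_e\|F_e\|/N=\tilde O(1+|E(H)|/N).$$

Also discard the particle once it exceeds $1/\beta$ times this bound. The total discard probability is at most $5\beta$, so discarded particles contribute at most $20L\beta<0.01$ to (8).

Sample $P=N\operatorname{polylog}n$ independent particles. For each survivor traveling from a copy of $i$ to a copy of $i'$, add $N/(4P)$ to $D_{ii'}$ and to $D_{i'i}$. The expected row sums are at most $1/2$, and $\mathbb E\,\mathcal E_D(\mathbf u)\ge0.74$.

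Each survivor yields a walk from $a_i$ to $a_{i'}$ in $H$, formed by its trajectory and two paths from (i). A particle yields a walk containing a given edge with probability at most $(2T+4)/N$.

By Chernoff bounds, w.h.p. all row sums are at most $1$, we have $\mathcal E_D(\mathbf u)\ge1/2$, and each edge lies on walks of total weight $O(1)$. Fill the diagonal to make the row sums equal to $1$. This is outcome (c), and the whole procedure is fast. ∎

### 7.5 Efficient Euclidean Partitioning

Partitions with a square-root separation bound are known to exist [CCG+98, KORW08], but sampling them directly takes time exponential in $k$ per point. We start from a product distribution of the kind used in [KORW08] and repeatedly shrink its support.

*Proof of Lemma 15.* Scale so that $r=1$. Let $q=\Theta(k)$ be a power of two with $0.96^q\le e^{-2k}/10$. Let $P=\lceil Cq^2\ln n\rceil$ for a large constant $C$, and let $\ell=\ln P$.

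Take a complete binary tree with $q$ leaves. At each node we construct nonnegative vectors $\psi(v)$, for $v\in U$, whose squared entries are at most $1/P$. Different nodes use independent randomness.

**Leaves.** Draw a standard Gaussian $g$ and put $t=\langle g,x(v)\rangle$. Give each integer $j$ with $|t-j|<1$ the entry $\cos(\frac\pi2(t-j))$. This is a unit vector, and it is $\pi/2$-Lipschitz in $t$. Replace each entry by $P$ copies scaled by $P^{-1/2}$. Then

$$\mathbb E\|\psi(u)-\psi(v)\|^2\le\tfrac{\pi^2}4\|x(u)-x(v)\|^2.$$

**Internal nodes.** Take the tensor product of the children's vectors. Its squared entries are at most $P^{-2}$. Define

$$\chi(t)=\sqrt{2/\ell}\,\sin\big(\pi(t+2\ell)/\ell\big)\quad\text{on }[-2\ell,-\ell],$$

and $\chi=0$ elsewhere. Then $\chi\le1$, $\int\chi^2=1$, and $\int\chi'^2=\pi^2/\ell^2$.

For each coordinate draw an independent uniform $\xi\in(0,1)$, shared by all vertices. Replace an entry $a>0$ by

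$$\tilde a=a\,\xi^{-1/2}\chi\big(\ln(a^2/\xi)\big),$$

and leave zeros unchanged. We have $\tilde a^2\le1/P$, and $\tilde a\ne0$ with probability at most $P^2a^2$.

The substitution $t=\ln(a^2/\xi)$ gives $\mathbb E\tilde a^2=a^2$. For two positive entries $a,b$ in the same coordinate, put $s=\ln(b^2/a^2)$. The same substitution gives

$$\mathbb E\,\tilde a\tilde b=ab\int\chi(t)\chi(t+s)\,dt\ge ab\Big(1-\frac{\pi^2s^2}{2\ell^2}\Big).$$

Here we used $\|\chi-\chi(\cdot+s)\|_2\le|s|\,\|\chi'\|_2$. Since $\sqrt{ab}\,|\ln(a/b)|\le|a-b|$, it follows that

$$\mathbb E(\tilde a-\tilde b)^2\le(1+4\pi^2/\ell^2)(a-b)^2.\tag{9}$$

This also holds if one entry is zero.

**Distances.** By induction, $\mathbb E\|\psi(v)\|^2=1$ at every node. Let $\rho_1,\rho_2\in[0,1]$ be the values of $\mathbb E\langle\psi(u),\psi(v)\rangle$ at two siblings. By independence, the tensor products have expected squared distance

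$$2-2\rho_1\rho_2\le(2-2\rho_1)+(2-2\rho_2).$$

Combining this with (9) and $\ell\ge\ln q$, at the root we obtain

$$\mathbb E\|\psi(u)-\psi(v)\|^2\le(1+4\pi^2/\ell^2)^{\log_2q}\,\frac{\pi^2q}4\,\|x(u)-x(v)\|^2=O(k)\,\|x(u)-x(v)\|^2.\tag{10}$$

**Norms and supports.** Given the children's vectors, a new squared norm is a sum of independent terms in $[0,1/P]$. Apply Chernoff bounds from the leaves upward. W.h.p., every replacement changes the squared norm by a factor within $1\pm1/(4q)$, so all squared norms lie in $[1/2,2]$. Likewise, w.h.p. all supports have size at most $4P^2$. We abandon the attempt if either bound fails. Drawing random values only for coordinates that occur makes the computation take time $\tilde O(|U|)$.

**The partition.** Give each root coordinate $j$ an independent exponential variable $E_j$. Assign $v$ to the coordinate minimizing $E_j/\psi_j(v)^2$. This is correlated sampling (cf. [KT02]): two vertices are separated with probability at most twice the total variation distance between their normalized squared vectors. That distance is $O(\|\psi(u)-\psi(v)\|)$, by Cauchy–Schwarz and the norm bounds. By (10), the expected number of cut edges is $O(\sqrt k\operatorname{len}(x))$.

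If $u$ and $v$ choose the same coordinate, then $|\langle g,x(u)-x(v)\rangle|<2$ at all $q$ leaves. When $\|x(u)-x(v)\|\ge1$, this has probability at most $0.96^q$.

In each part with more than $e^{-k}|U|$ vertices, choose a uniform center $z$ and a uniform radius in $[1,2]$. The vertices whose images lie farther than this radius from $x(z)$ become a separate part. This cuts at most $\operatorname{len}(x)$ further edges in expectation. The expected total number of vertices split off is at most

$$\frac{e^k}{|U|}\cdot|U|^2\cdot0.96^q\le\frac{e^{-k}|U|}{10}.$$

By Markov's inequality, with constant probability the cut bound holds and all split-off parts have at most $e^{-k}|U|$ vertices. Both conditions can be checked, so $O(\log n)$ attempts suffice. ∎

## References

- **[ADK25]** D. Agassy, D. Dorfman, H. Kaplan. Improved tree sparsifiers in near-linear time. arXiv:2511.06574.
- **[AHK12]** S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing*, 2012.
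- **[AK16]** S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. *J. ACM*, 2016.
- **[Ana26]** A. Anand. Greedy region growing: improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237.
- **[BFR19]** J. Bierkens, P. Fearnhead, G. Roberts. The Zig-Zag process and super-efficient sampling for Bayesian analysis of big data. *Ann. Statist.*, 2019.
- **[BJS26]** N. Bansal, A. Jambulapati, T. Saranurak. Expander decomposition with almost optimal overhead. arXiv:2602.15015.
- **[BKR03]** M. Bienkowski, M. Korzeniowski, H. Räcke. A practical algorithm for constructing oblivious routing schemes. SPAA 2003.
- **[CCG+98]** M. Charikar, C. Chekuri, A. Goel, S. Guha, S. Plotkin. Approximating a finite metric by a small number of tree metrics. FOCS 1998.
- **[HHR03]** C. Harrelson, K. Hildrum, S. Rao. A polynomial-time tree decomposition to minimize congestion. SPAA 2003.
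- **[HMR25]** M. Henzinger, R. Münk, H. Räcke. An improved quality hierarchical congestion approximator in near-linear time. arXiv:2511.03716.
- **[KORW08]** G. Kindler, R. O'Donnell, A. Rao, A. Wigderson. Spherical cubes and rounding in high dimensions. FOCS 2008.
- **[KP15]** D. Kang, J. Payor. Flow rounding. arXiv:1507.08139.
- **[KRV09]** R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
- **[KT02]** J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. *J. ACM*, 2002.
- **[LL25]** J. Li, O. Li. A simple and fast algorithm for fair cuts. IPCO 2025.
- **[LNPS23]** J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023.
- **[OV11]** L. Orecchia, N. Vishnoi. Towards an SDP-based approach to spectral methods. SODA 2011.
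- **[Pen16]** R. Peng. Approximate undirected maximum flows in $O(m\operatorname{polylog}(n))$ time. SODA 2016.
- **[Räc02]** H. Räcke. Minimizing congestion in general networks. FOCS 2002.
- **[Räc08]** H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- **[RS14]** H. Räcke, C. Shah. Improved guarantees for tree cut sparsifiers. ESA 2014.
- **[RST14]** H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
- **[Sey95]** P. Seymour. Packing directed circuits fractionally. *Combinatorica*, 1995.
- **[She09]** J. Sherman. Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut. FOCS 2009.
- **[She13]** J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- **[SJ26]** J. Spalding-Jamieson. Optimal average distortion for non-expansive embeddings of Euclidean metrics into the line. arXiv:2610.41945.
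- **[SW19]** T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- **[Vau26]** T. Vaughn. Cut–matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
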